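\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\G{\Gamma}\def\k{\kappa}\def\l{\lambda}\def\a{\alpha}
\def\z{\zeta}\def\o{\omega}\def\ve{\varepsilon}\def\t{\tau}
\def\cH{\mathcal H}\def\cS{\mathcal S}\def\cF{\mathcal F}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Res{\operatorname{Res}}\def\diag{\operatorname{diag}}
\def\dist{\operatorname{dist}}

\title{Periodic Schr\"odinger operator with a planar defect: the absolute continuity problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study a Schr\"odinger operator on $\R^d$, $d=2,3$, whose potential is smooth and periodic outside a flat layer, and is bounded and periodic along the layer inside it. The two half-crystals may be shifted or inverted with respect to each other. We prove that the spectrum is purely absolutely continuous. In particular, the waves guided by the layer form no bound states. The proof continues a Jost determinant to the nonphysical sheets and controls the sheets which can be reached.
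\end{abstract}

\section{Introduction.}

Let $H=-\Delta+q$ act in $L^2(\R^d)$, $d=2,3$. We write $x=(x',z)$ with $x'\in\R^{d-1}$, $z\in\R$. Let $\G\subset\R^d$ be a lattice such that $\G_0=\G\cap\{z=0\}$ has rank $d-1$. The unperturbed operators are $H^\pm=-\Delta+V^\pm$, where
\begin{equation}\label{V}
V^-\in C^\infty(\R^d/\G;\R),\qquad V^+(x)=V^-(x_0+x)\quad\text{or}\quad V^+(x)=V^-(x_0-x)
\end{equation}
for some $x_0\in\R^d$. The potential $q$ satisfies, for some $L>1$,
\begin{equation}\label{q}
q\in L^\infty(\R^d/\G_0;\R),\qquad q(x)=V^\pm(x)\quad\text{for}\quad \pm z>L.
\end{equation}
If $V^+=V^-$, then $H$ describes a crystal with a planar defect, or a slab waveguide. The other cases of (\ref{V}) describe stacking faults and inversion domain walls. We make no smallness, symmetry or separability assumption.

For $q=V^-$ the spectrum is absolutely continuous by the theorem of Thomas \cite{T}. A layer can create new spectrum, carried by waves which run along it and decay across it. Such waves were studied by Davies and Simon \cite{DS}, by Kuchment and Ong \cite{KO} for waveguides, by Hempel and Kohlmann \cite{HK} for dislocations, and by Fefferman, Lee-Thorp and Weinstein \cite{FLW} for domain walls. They are expected to propagate, so that $H$ has no eigenvalues. This is a known problem of the theory of periodic media, see \cite{KO}, \cite{HR} and the survey \cite{Ku}.

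In \cite{FK} Filonov and Klopp proved absolute continuity, in every dimension, for a constant background and superexponentially decaying defects.

In \cite{HR} Hoang and Radosz excluded eigenvalues for a periodic background when $d=2$ and $V^+=V^-$. They treat the Helmholtz form of the equation, with bounded coefficients. This is the closest earlier result. We know of none for a general periodic background in $d=3$. The work on irreducibility of Fermi and Bloch varieties, such as \cite{KV}, \cite{Li}, concerns localized defects or fully periodic operators.

In \cite{IK} Iantchenko and Korotyaev studied finitely supported perturbations of periodic Jacobi operators (see \cite{K} for the Hill operator). They continue the Wronskian $\hat w$ of the Jost solutions to the second sheet and multiply its values over the sheets. The product $\cF=\hat w\hat w^*$ vanishes at all eigenvalues and resonances, and its leading term is found from the asymptotics at infinity on each sheet.

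Here we apply this idea to the fibers of $H$, which are compactly supported perturbations of operators periodic in $z$. The variable is now the quasimomentum along the layer, and the energy is fixed. The new difficulty is that there are infinitely many sheets, and on most of them no useful asymptotics is available.

To state the results, recall that $H$ is the direct integral over $\k\in\R^{d-1}/\G_0^*$ of the operators
$$
H(\k)=(-i\nabla'+\k)^2-\partial_z^2+q\quad\text{in}\quad L^2(\R^d/\G_0).
$$
Here $^*$ denotes the dual lattice, and $H^\pm(\k)$ are defined in the same way. If $b=(b',b_z)$ runs over $\G^*$, then $b'$ runs over $\G_0^*$. The vectors with $b'=0$ are $(0,n\beta)$, $n\in\Z$, for some $\beta>0$. For $k=(\k,t)\in\C^d$ put $k^2=k\cdot k$ (no complex conjugation), and define in $\ell^2(\G^*)$ the matrices
$$
\cH^\pm(k)_{b,\tilde b}=\big((k+b)^2-\l\big)\delta_{b,\tilde b}+V^\pm_{b-\tilde b},
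$$
where $V_b^\pm$ are the Fourier coefficients. By (\ref{V}), $\cH^+(k)$ is conjugate by a diagonal unitary matrix to $\cH^-(k)$ or to its transpose. Hence the set of {\it Floquet exponents}
$$
Z(\k)=\{t\in\C/\beta\Z:\ \cH^\pm(\k,t)\ \text{is not invertible}\}
$$
is the same for both signs. It is discrete (Lemma \ref{L22}). The dependence on $\l$ is not shown.

\begin{definition}
The physical sheet over $\k$ is the set $\{t\in Z(\k):\Im t>0\}$. A sheet over $\k$ is a subset $T\subset Z(\k)$ whose symmetric difference with the physical sheet is finite. The points of this difference are called displaced.
\end{definition}

To each sheet we attach a Jost determinant $w(\k,T)$, see (\ref{w}). The analogue of $\hat w\hat w^*$ is the finite product
\begin{equation}\label{F}
\cF_M(\k)=\prod_T w(\k,T)
\end{equation}
over the sheets whose displaced points lie in the strip $|\Im t|\le 2M$.

\begin{theorem}\label{T1}
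Let $d=2$ or $3$ and let (\ref{V}), (\ref{q}) hold. Then the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

Its main ingredient is the absence of flat bands. The energy may lie in a gap or in the spectrum of $H^\pm$.

\begin{theorem}\label{T2}
Under the same assumptions, for each $\l\in\R$ the set of $\k\in\R^{d-1}$ such that $\l$ is an eigenvalue of $H(\k)$ has measure zero.
\end{theorem}

The proof has three parts.
\begin{enumerate}
\item Continuation. A flat band makes $w$ vanish identically on some sheet, and this persists along a ray $\k=\xi+is\o$.
\item Confinement. The displaced points stay in a narrow strip, so that $\cF_M$ vanishes at the end of the ray.
\item Asymptotics. For a suitable end point no factor of $\cF_M$ vanishes.
\end{enumerate}
For $d=2$ the exponents lie, at large $|\Im t|$, near separated horizontal lines, and this is used in \cite{HR}. For $d=3$ they sweep through all levels of $\Im t$ and collide. We show that they can nevertheless cross a distant level essentially in one direction only. Define
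$$
\Omega=\{\o\in\R^{d-1}:\ |\o|=1,\ |\o\cdot c'|\ge\gamma|c'|^{-2}\ \text{for all}\ c'\in\G_0^*\setminus\{0\}\},
$$
with $\gamma>0$ so small that $\Omega$ has positive measure on the sphere (for $d=2$, $\Omega=\{\pm1\}$).

\begin{theorem}\label{T3}
For each $\l\in\R$ there is $M_0$ with the following property. Let $M\ge M_0$, $\xi\in\R^{d-1}$, $\o\in\Omega$ and $0\le s_1\le s_2\le\exp(M^{3/2})$. Let $t(s)\in Z(\xi+is\o)$ be continuous on $[s_1,s_2]$. If $|\Im t(s_1)|\le M$, then $|\Im t(s_2)|<2M$.
\end{theorem}

{\bf Remarks.} 1) Suppose that a dielectric function $\epsilon$ satisfies the conditions imposed on $q$. Theorem \ref{T1} with $q=-\l\epsilon$ shows that $-\Delta\psi=\l\epsilon\psi$, $\l\in\R$, has no nonzero solution in $L^2(\R^d)$.

2) We do not treat line defects in $\R^3$, dimensions $d\ge4$, nonsmooth backgrounds, or two unrelated crystals.

3) Continuation of the resolvent by deforming the quasimomentum contour is used in \cite{G}, \cite{FK}, \cite{HR}. Lemma \ref{L21} is a form of the nonresonant perturbation theory of \cite{FKT}, \cite{Ka}. The passage from Theorem \ref{T2} to Theorem \ref{T1} follows the usual scheme for analytic families, cf.\ \cite{FK}.

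{\bf Plan of the paper.} Section \ref{S21} describes the Floquet exponents, and Section \ref{S22} introduces the Jost determinant. In Section \ref{S31} we prove Theorem \ref{T3}. In Section \ref{S32} we estimate the determinant on all sheets of (\ref{F}). Sections \ref{S33} and \ref{S34} contain the proofs of Theorems \ref{T2} and \ref{T1}.

\section{Preliminaries.}

\subsection{Floquet exponents.}\label{S21}

Put $Q=V^--\l$ and $\a=2+2\sum_c|Q_c|$. A {\it path} is a sequence $b_0,\dots,b_{m+1}$ in $\G^*$, $m\ge0$. Its inner points are $b_1,\dots,b_m$ and its length is $\sum|b_j-b_{j+1}|$. Its weight and its majorant are
$$
(-1)^m\prod_{j=0}^mQ_{b_j-b_{j+1}}\prod_{j=1}^m\frac1{(k+b_j)^2},\qquad
\mathfrak m=(2\a)^{-m}\prod_{j=0}^m|Q_{b_j-b_{j+1}}|.
$$
Summing over the paths with $m$ inner points and one end fixed, we have, for every $n$,
\begin{equation}\label{maj}
\sum\mathfrak m\le\frac\a2\,4^{-m},\qquad \sum\mathfrak m\,(1+\text{length})^n\le C_n2^{-m}.
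\end{equation}
For the second bound choose $\vartheta\in(0,1)$ such that $\sum|Q_c|(1+\vartheta|c|)^n\le\a$, and use that $(1+\vartheta|c|)^n$ is submultiplicative.

We call $\z\in\C^d$ {\it $R$-regular} if $|2\z\cdot c+c^2|\ge10\a$ for all $c\in\G^*$ with $0<|c|\le R$. Let $\z$ be $R$-regular and $|\z^2|<8\a$. Then $|(\z+c)^2|>2\a$ for these $c$. Let $W_R(\z)$ be the sum of the weights, with $k=\z$, of the paths from $0$ to $0$ whose inner points satisfy $0<|c|\le R$. It is holomorphic near $\z$, and $|W_R|\le\a$. We put
$$
\mu_R(\z)=\z^2+W_R(\z),\qquad \cS(k)=\{b\in\G^*:\ |(k+b)^2|<2\a\}.
$$

\begin{lemma}\label{L21}
Let $\cH^-(k)$ be non-invertible. Then $\cS(k)\neq\emptyset$. If $k+b$ is $R$-regular for every $b\in\cS(k)$, then some $b\in\cS(k)$ satisfies $|\mu_R(k+b)|\le C_nR^{-n}$.
\end{lemma}

{\bf Proof.} The set $\cS=\cS(k)$ is finite. The block of $\cH^-(k)$ on its complement is invertible by the Neumann series. So $\cS\ne\emptyset$, and the Schur complement on $\cS$ is singular. Its $(b,\tilde b)$ entry is $(k+b)^2\delta_{b,\tilde b}$ plus the sum of the weights of the paths from $b$ to $\tilde b$ with inner points outside $\cS$.

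By regularity, the ball of radius $R$ about $b\in\cS$ contains no other point of $\cS$. Hence the Schur complement differs from $\diag\mu_R(k+b)$ only by paths of length greater than $R$. By (\ref{maj}) and the Schur test, the difference has norm at most $C_nR^{-n}$. \qed

\begin{lemma}\label{L22}
i) For all $\k\in\C^{d-1}$ and $\l\in\C$ the set $Z(\k)$ is discrete, and $\cH^\pm(\k,t)^{-1}$ is meromorphic in $t$.\\
ii) Suppose that the lines $\Im t=\pm Y$ miss $Z(\k_0)$ for $\l=\l_0$. Then this remains true for $(\k,\l)$ near $(\k_0,\l_0)$, and the exponents between the lines are the roots of finitely many monic polynomials in $t$ with coefficients holomorphic in $(\k,\l)$.
\end{lemma}

{\bf Proof.} Locally in $(k,\l)$ we can take the Schur complement on one fixed finite set. It is holomorphic, and the exponents are the zeros of its determinant. By the Weierstrass preparation theorem, it remains to find for each $(\k,\l)$ one $t\notin Z(\k)$.

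Consider the band $y\le\Im t\le2y$ in $\C/\beta\Z$, with $y$ large. If $b\in\cS(\k,t)$, then $|b'|\le Cy$, and $t$ lies in a disc of radius $2\a/y$ determined by $b'$. These discs have total area $O(y^{d-3})$, while the band has area $\beta y$. So $\cS(\k,t)=\emptyset$ for some $t$, and Lemma \ref{L21} applies. \qed

\subsection{The Jost determinant on the sheets.}\label{S22}

Let $X=\{x\in\R^d/\G_0:|z|<L\}$, with $dx'$ normalized to total mass one. Functions on $X$ are extended by zero. For $f=\sum f_{b'}(z)e^{ib'\cdot x'}\in L^2(X)$ put
$$
\hat f_b(t)=\int f_{b'}(z)e^{-i(t+b_z)z}dz,\qquad
\Phi^\pm(\k,t)f=\sum_b\big(\cH^\pm(\k,t)^{-1}\hat f(t)\big)_b\,e^{ib'\cdot x'+i(t+b_z)z}.
$$
The operators $\Phi^\pm:L^2(X)\to H^2(X)$ are meromorphic and $\beta$-periodic in $t$. For a sheet $T$ we define
\begin{equation}\label{G}
G^\pm(\k,T)=\frac1{2\pi}\int_{\Im t=Y}\Phi^\pm(\k,t)\,dt+i\sum_{t\in T,\ \Im t<Y}\Res_t\Phi^\pm .
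\end{equation}
The integral is over one period. The line $\Im t=Y>0$ misses $Z(\k)$ and lies above all displaced points, and its choice is immaterial. If $\k$ is real and $\Im\l>0$, then no exponent is real, and on the physical sheet $G^\pm$ is the resolvent $(H^\pm(\k)-\l)^{-1}$ restricted to $X$.

Fix a smooth $\chi(z)$ with $\chi=0$ for $z\le-1$ and $\chi=1$ for $z\ge1$. We have $[-\Delta,\chi]\psi=-2\partial_z(\chi'\psi)+\chi''\psi$. Define
\begin{equation}\label{K}
K(\k,T)=(G^+-G^-)[-\Delta,\chi]-G^+\chi(q-V^+)-G^-(1-\chi)(q-V^-).
\end{equation}
This operator maps $H^1(X)$ into $H^2(X)$. So it belongs to the Schatten class of order $4$ on $H^1(X)$, and we set
\begin{equation}\label{w}
w(\k,T)=\det{}_4\big(I-K(\k,T)\big).
\end{equation}
Thus $w=0$ if and only if $I-K$ has a kernel.

Suppose that the distinct exponents in the strip of Lemma \ref{L22} ii) are holomorphic functions of a parameter and do not meet. Then we can {\it transport} a sheet whose displaced points lie in the strip: each exponent in the strip keeps its membership in $T$, and the others are assigned by the sign of $\Im t$. By (\ref{G}), $w$ is holomorphic along a transported sheet.

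\begin{lemma}\label{L23}
i) Let $\k$ be real, $\Im\l>0$ and $T$ physical. If $f\in L^2(X)$ and $\psi=(H(\k)-\l)^{-1}f$, then on $X$
$$
(I-K)\psi=G^+\chi f+G^-(1-\chi)f.
$$
For fixed $\k$, the function $w$ is holomorphic in $\Im\l>0$ and is not identically zero.\\
ii) Suppose that Theorem \ref{T2} fails at $\l$. Then there are $\delta\in(0,1)$ and a ball in $\C^{d-1}$ with real centre, on which the line $\Im t=\delta$ misses $Z(\k)$ and $w(\k,T_\delta)=0$. Here $T_\delta=\{t\in Z(\k):\Im t>\delta\}$.
\end{lemma}

{\bf Proof.} If $(H(\k)-\l)\psi=f$, then $\psi^+=\chi\psi$ and $\psi^-=(1-\chi)\psi$ satisfy $(H^\pm(\k)-\l)\psi^\pm=f^\pm$, where
\begin{align*}
f^+&=\chi f+[-\Delta,\chi]\psi-\chi(q-V^+)\psi,\\
f^-&=(1-\chi)f-[-\Delta,\chi]\psi-(1-\chi)(q-V^-)\psi
\end{align*}
are supported in $\overline X$. This gives the identity in i). As $\l\to i\infty$, the operators $G^\pm:L^2(X)\to H^1(X)$ tend to zero in norm. So $w\ne0$ there.

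ii) Let $\psi$ be an eigenfunction and $f=0$. For almost every real $t$, the Fourier transform of $\psi^\pm$ equals $\cH^\pm(\k,t)^{-1}\hat f^\pm(t)$. This function is meromorphic and locally square integrable on $\R$, so it has no real poles. Choose a rational $\delta\in(0,1)$ such that no exponent has $0<\Im t\le\delta$. Moving the inversion integral to $\Im t=\delta$, we get $\psi^\pm=G^\pm(\k,T_\delta)f^\pm$ on $X$. Hence $\psi=K\psi$ on $X$. Also $\psi\ne0$ on $X$, since otherwise $f^\pm=0$ and $\psi^\pm=0$. Thus $w(\k,T_\delta)=0$.

One value of $\delta$ serves a set of real $\k$ which is not null. The function $w(\k,T_\delta)$ is holomorphic on the open set where the line misses $Z(\k)$. So it vanishes identically on some ball with real centre. \qed

\section{Absolute continuity problem.}

In Sections \ref{S31}--\ref{S33} the real number $\l$ is fixed.

\subsection{Confinement of the exponents. Proof of Theorem \ref{T3}.}\label{S31}

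In this section $M$ is large, and the constants do not depend on $M$, $\xi$ or $\o\in\Omega$. By the reflection $z\to-z$ it suffices to consider $\Im t>0$. The following lemma allows us to ignore how the exponents behave at collisions.

\begin{lemma}\label{L31}
Let $y$ be a continuous real function on $[s_1,s_2]$, and let $y_i$ be finitely many nonincreasing functions on intervals $J_i$. Suppose that for every $s$ there is $i$ with $s\in J_i$ and $|y(s)-y_i(s)|\le\delta_i$. Then $y(s_2)-y(s_1)\le2\sum\delta_i$.
\end{lemma}

{\bf Proof.} For $y(s_1)<\ell<y(s_2)$ let $s(\ell)$ be the first point where $y=\ell$. It increases with $\ell$. If $\ell<\ell'$ and the same index $i$ serves $s(\ell)$ and $s(\ell')$, then
$$
\ell'\le y_i(s(\ell'))+\delta_i\le y_i(s(\ell))+\delta_i\le\ell+2\delta_i.
$$
So the levels served by $i$ form a set of diameter at most $2\delta_i$. \qed

\medskip
Put $\k(s)=\xi+is\o$. For $b'\in\G_0^*$ and $\z=(\k(s)+b',\z_z)$ we write
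\begin{equation}\label{coord}
\k(s)+b'=(a+is)\o+\sigma,\qquad \z_z=r+ih,\qquad u=\z^2,
\end{equation}
where $a,r,h$ are real and $\sigma\perp\o$ is a real vector ($\sigma=0$ if $d=2$). Then
$$
\Im u=2(as+rh),\qquad \Re u=a^2+r^2+|\sigma|^2-s^2-h^2 .
$$
Expanding the product $(as+rh)(ah+rs)$, we obtain
\begin{equation}\label{id}
(s^2+h^2)(ar+sh)=sh\big(|\sigma|^2-\Re u\big)+\tfrac12(ah+rs)\Im u .
\end{equation}
If $\z_z\ne0$ depends smoothly on $s$, and the dot denotes $d/ds$, then
\begin{equation}\label{dot}
\dot u=2i(a+is)+2\z_z\dot\z_z,\qquad
\dot h=-\frac{ar+sh}{|\z_z|^2}+\Im\frac{\dot u}{2\z_z}.
\end{equation}
For $u\equiv0$ these formulas give $\dot h\le0$ wherever $h>0$. Therefore the continuous function
$$
h_{b'}(s)=\Big|\Im\sqrt{-(\k(s)+b')^2}\Big|
$$
is nonincreasing: the free exponents move towards the real axis.

Cut $[0,\exp(M^{3/2})]$ at $M^{11/10}$ into an {\it early} and a {\it late} part. Divide each part into intervals $I$ of length comparable to $\t^{-2}$, where $\t=\t_I=M+\min I$. Put $R=R_I=\t^{1/100}$ and
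$$
U(I,b')=\{\z=(\k(s)+b',\z_z):\ s\in I,\ \Im\z_z>0,\ |\z^2|<8\a\}.
$$
We call the pair $(I,b')$ {\it active} if this set contains a point with $M\le h\le2M$. In that case $|\z|\le C\t$ on $U(I,b')$, so each $I$ belongs to at most $C\t^2$ active pairs.

For an active pair, $\z_z^2$ varies by $O(1)$ on $U(I,b')$, and it stays at distance at least $M^2/2$ from $[0,\infty)$. Hence $U(I,b')$ has diameter $O(1/M)$. For each $s\in I$, the variable $u$ is a holomorphic coordinate on the corresponding slice, and it fills the disc $|u|<8\a$. An active pair is {\it regular} if all points of $U(I,b')$ are $R$-regular, and {\it resonant} otherwise.

\begin{lemma}\label{L32}
i) An active pair with late $I$ is regular, and $|(\z+c)^2|\ge M/C$ for $\z\in U(I,b')$ and $0<|c|\le R$.\\
ii) At most $CM^{6/5}$ vectors $b'$ occur in resonant pairs.
\end{lemma}

{\bf Proof.} i) We have $\Im\z\cdot c=s\,\o\cdot c'+hc_z$. If $c'=0$, its modulus is at least $\beta(M-1)$. If $c'\neq0$, it is at least $\gamma sR^{-2}-3MR\ge M$, because $M\le s^{10/11}$ and $R\le(2s)^{1/100}$.

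ii) Only early intervals matter. Put $R_*=(2M^{11/10})^{1/100}$. A resonant pair gives a point $\z=\theta+i\eta\in U(I,b')$, with $\theta,\eta$ real, and a vector $c$ with $0<|c|\le R_*$, such that
$$
|\theta\cdot c|+|\eta\cdot c|\le CR_*^2,\qquad |\theta\cdot\eta|+\big||\theta|^2-|\eta|^2\big|\le C,\qquad |\eta|\ge M-1 .
$$
For $d=2$ the vectors $\theta,\eta$ are almost orthogonal. Then $|c|\le CR_*^2/M$, which is impossible.

Let $d=3$. The vector $\eta$ lies in the plane spanned by $(\o,0)$ and $(0,1)$. The projection of $c$ to this plane has length at least $R_*^{-2}/C$, since $\o\in\Omega$. Let $n_c$ be a unit vector in this plane orthogonal to $c$. Then $\dist(\eta,\R n_c)\le CR_*^4$, and so $|\theta\cdot n_c|\le CR_*^4$. Consequently $\theta$ is within $CR_*^4$ of the line $\R(n_c\times c)$, which depends only on $c$ and $\o$.

Since $\theta=(\xi+b',r)$ and $|\theta|\le CM^{11/10}$, each $c$ gives at most $CM^{11/10}R_*^4$ vectors $b'$. There are at most $CR_*^3$ vectors $c$, and $M^{11/10}R_*^7\le CM^{6/5}$. \qed

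\begin{lemma}\label{L33}
For each regular pair there is a smooth function $h_{I,b'}$ on $I$ such that
\begin{equation}\label{close}
|\Im\z_z-h_{I,b'}(s)|\le|\mu_R(\z)|\quad\text{for}\quad\z\in U(I,b'),\ |\z^2|<2\a .
\end{equation}
Moreover $\dot h_{I,b'}\le v(s)$, where $v=C_1M^{-9/10}$ on the early part and $v=C_1/(Ms)$ on the late part.
\end{lemma}

{\bf Proof.} Fix $s$ and regard $W_R$ as a function of $u$. It is bounded by $\a$ for $|u|<8\a$, so $|\partial_uW_R|\le1/6$ for $|u|\le2\a$. Thus $\mu_R=u+W_R$ has exactly one zero $u(s)$. It is simple, $|u(s)|\le\a$, and $|\mu_R|\ge\frac56|u-u(s)|$ for $|u|\le2\a$. Let $\z(s)$ be the corresponding point and $h_{I,b'}(s)=\Im\z_z(s)$. Since $|\z_z+\z_z(s)|\ge M$, we get (\ref{close}).

Now differentiate $u=-W_R(\z)$ along $\z(s)$. Each denominator $(\z+c)^2$ has derivative $\dot u+2\dot\z\cdot c$. Put $\Theta=\max_{0<|c|\le R}|(\z+c)^2|^{-2}\le(2\a)^{-2}$. The derivative of the weight of a path is at most
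$$
2\a\Theta\,\mathfrak m\cdot m\big(|\dot u|+2|\dot\z|\cdot\text{length}\big).
$$
By (\ref{maj}), $|\dot u|\le\frac19|\dot u|+C\Theta|\dot\z|$. We have $|\dot\z|\le1+|\dot\z_z|$ and $M/2\le|\z_z|\le C\t$. So the first formula of (\ref{dot}) gives $|\dot\z|\le C\t/|\z_z|$, and then $|\dot u|\le C\Theta\t/|\z_z|$. Now (\ref{id}) and (\ref{dot}) yield
\begin{equation}\label{drift}
\dot h\le\frac1{|\z_z|^2}\Big(-\frac{sh|\sigma|^2}{s^2+h^2}+C+C\Theta\t\Big).
\end{equation}
On the early part this is at most $C\t/M^2\le CM^{-9/10}$.

On the late part $\t\le2s$, and $\Theta\le C/M^2$ by Lemma \ref{L32}. If $|\sigma|^2\ge(s^2+h^2)/2$, then the bracket in (\ref{drift}) is negative. Otherwise $a^2+r^2\ge s^2/3$. Since $|as+rh|\le\a$ and $h\le s$, we also have $|a|\le|r|+1$. Hence $|\z_z|\ge s/C$ and $\dot h\le C(s^{-2}+M^{-2}s^{-1})\le C/(Ms)$. \qed

\medskip
{\bf Proof of Theorem \ref{T3}.} Suppose it fails. After shrinking the interval we may assume that $\Im t(s_1)=M$, $\Im t(s_2)=2M$ and $M\le\Im t\le2M$ in between. Let $s\in I$ and $k=(\k(s),t(s))$. For each $b\in\cS(k)$ the pair $(I,b')$ is active. There are two cases.

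If one of these pairs is resonant, then $|(k+b)^2|<2\a$ gives
$$
|\Im t(s)-h_{b'}(s)|\le2\a/M .
$$
If all of them are regular, then Lemma \ref{L21} with $n=700$ and (\ref{close}) give, for one of them,
$$
|\Im t(s)-h_{I,b'}(s)|\le\t_I^{-6}.
$$
Subtract $\int_0^sv$ from $\Im t$, $h_{b'}$ and $h_{I,b'}$. The last two families are then nonincreasing. By Lemma \ref{L31} and Lemma \ref{L32} ii),
$$
M\le\int_0^{\exp(M^{3/2})}v\,ds+CM^{6/5}\cdot\frac{4\a}M+C\sum_I\t_I^2\,\t_I^{-6}\le CM^{1/2}+CM^{1/5}+\frac CM .
$$
This is false for large $M$. \qed

\subsection{Estimates on all sheets.}\label{S32}

Let $N$ be large and put
$$
M=(\log N)^{2/3},\qquad \ve=N^{-11/20},\qquad \theta=N^{-1/40}.
$$
Let $\overline V$ be the common mean value of $V^\pm$ and $E=\l-\overline V$. Put $p_b(k)=(k+b)^2-E$, and let $\pm\rho_{b'}$ be the square roots of $E-(\k+b')^2$. Thus $p_b=(t+b_z)^2-\rho_{b'}^2$.

\begin{lemma}\label{L34}
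Let $\mathcal B\subset\R^{d-1}$ be a ball. For large $N$ there is $\k_*=\xi+is_*\o$, with $\xi\in\mathcal B$, $\o\in\Omega$ and $N/2\le s_*\le N$, at which the following holds.\\
i) $|\rho_{b'}|\ge N^{1/3}$ for all $b'$, and $|\rho_{b'}|\ge N^{3/5}$ whenever $|\Im\rho_{b'}|\le3M$.\\
ii) If $|\Im t|\le4M$, then $|p_b(\k_*,t)|\le3\ve$ for at most one $b$.
\end{lemma}

{\bf Proof.} We may assume that $\mathcal B$ lies in a fundamental domain of $\G_0^*$. The admissible $\k$ form a set of measure at least $N^{d-1}/C$. We show that each condition fails on a set of measure $o(N^{d-1})$.

i) For $d=2$ we always have $|\rho_{b'}|\ge N/3$. Let $d=3$, fix $s\o$ and use (\ref{coord}). With $\rho=\rho_{b'}$,
\begin{equation}\label{rho}
|a|s=|\Re\rho\,\Im\rho|,\qquad \Re\rho^2=E+s^2-a^2-|\sigma|^2 .
\end{equation}
If $|\rho|<N^{1/3}$, then $|a|$ and $\big||\sigma|-s\big|$ are $O(N^{-1/3})$. If $|\rho|<N^{3/5}$ and $|\Im\rho|\le3M$, then $|a|\le CMN^{-2/5}$ and $\big||\sigma|-s\big|\le CN^{1/5}$. So $\xi+b'$ lies in a set of area $O(MN^{-1/5})$, and the bad $\xi$ have measure $o(1)$.

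ii) Suppose that $|p_b|,|p_{b+c}|\le3\ve$ at some $t$, with $c\ne0$. Then $\z=k+b$ satisfies $N/2\le|\z|\le CN$, and $|c|\le CN$. Both values are at most $4\ve$ on a $t$-disc of radius $\ve/(CN)$. Therefore the measure of the bad $\k$ is at most
$$
CN^2\ve^{-2}\sum_{0<|c|\le CN}\operatorname{vol}\big\{\z:\ \tfrac N2\le|\z|\le CN,\ |\z^2-E|\le4\ve,\ |2\z\cdot c+c^2|\le8\ve\big\}.
$$
The last condition confines the component $\z_\parallel$ along $c$ to a disc of radius $4\ve/|c|$. Fix this component.

For $d=3$, $\z_\perp^2$ is a product $z_1z_2$ of two linear coordinates. A set of the form $\{|z_1z_2-\text{const}|\le4\ve,\ |z_j|\le CN\}$ has volume $O(\ve^2\log N)$. Since $\sum|c|^{-2}\le CN$, the bad measure is $O(N^3\ve^2\log N)=o(N^2)$.

For $d=2$ we have $|\z_\perp|\ge N/4$, so $\z_\perp$ lies in a set of area $O(\ve^2N^{-2})$. The bad measure is $O(\ve^2\log N)$. \qed

\begin{lemma}\label{L35}
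For large $N$ there is $Y\in(2M+1,2M+2)$ such that the lines $\Im t=\pm Y$ miss $Z(\k_*)$, and the exponents between them are distinct holomorphic functions of $\k$ near $\k_*$. Moreover, $\cF_M(\k_*)\ne0$.
\end{lemma}

{\bf Proof.} We work at $\k=\k_*$ and write $\langle b\rangle=1+|b|$.

{\it 1) Discs.} Let $t_j$ be the zeros of the functions $p_b$ with $|\Im t_j|\le3M$, taken modulo $\beta$. Let $p_{b_j}(t_j)=0$ and $\rho_j=t_j+(b_j)_z$. Each $b'$ occurs at most twice among the $b_j'$. The discs
$$
D_j=\{|t-t_j|\le\ve/|\rho_j|\}
$$
are disjoint by Lemma \ref{L34} ii). By (\ref{rho}), the corresponding $b'$ have $|a|\le CM$ and $|\sigma|\le CN$. So there are $O(MN)$ discs, and the sum of their radii is $O(MN\ve N^{-3/5})=o(1)$. Choose $Y\in(2M+1,2M+2)$ so that the lines $\Im t=\pm Y$ miss all the discs.

{\it 2) The inverse outside the discs.} Let $|\Im t|\le Y$, with $t$ outside the open discs. We use the elementary bound
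\begin{equation}\label{p}
|p_b|\ge\max\{|\rho_{b'}|,|t+b_z|\}\,\dist\big(t+b_z,\{\pm\rho_{b'}\}\big).
\end{equation}
It gives $|p_b|\ge\ve$ for all $b$, and $|p_b|\ge N^{1/3}$ if $|\Im\rho_{b'}|>3M$. We claim that
\begin{equation}\label{pair}
|p_b\,p_{b+c}|\ge\ve N^{3/5}/C=\theta^{-2}/C\quad\text{for}\quad0<|c|\le N^{1/10}.
\end{equation}
If $c'\ne0$, then $|\Im(p_{b+c}-p_b)|\ge\gamma N^{4/5}-CMN^{1/10}$, so one factor exceeds $N^{3/5}$. If $c'=0$ and $|\Im\rho_{b'}|>3M$, both factors are at least $N^{1/3}$. In the remaining case $|\rho_{b'}|\ge N^{3/5}$, and one of the points $t+b_z$, $t+b_z+c_z$ is at distance at least $\beta/2$ from both $\pm\rho_{b'}$. This proves (\ref{pair}).

Let $\Lambda=\diag|p_b|^{-1/2}$ and $\cH^0=\diag p_b$. The matrix $\Lambda(\cH^\pm-\cH^0)\Lambda$ has zero diagonal. Its entries are $O(\theta\langle b-\tilde b\rangle^{-8})$. For $|b-\tilde b|\le N^{1/10}$ this follows from (\ref{pair}), and for the other entries from $|p_b|\ge\ve$ and the smoothness of $V^\pm$. Since $\Lambda\cH^0\Lambda$ is diagonal and unitary, the Neumann series gives
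\begin{equation}\label{inv}
(\cH^\pm)^{-1}-(\cH^0)^{-1}=\Lambda\mathcal E\Lambda,\qquad |\mathcal E_{b,\tilde b}|\le C\theta\langle b-\tilde b\rangle^{-8}.
\end{equation}

{\it 3) Residues.} Let $D_j$ lie between the lines. In $D_j$ the same argument inverts the block of $\cH^\pm$ with the index $b_j$ removed. The Schur complement on $\{b_j\}$ is a holomorphic scalar, equal to $p_{b_j}(1+O(\theta))$ on $\partial D_j$ by (\ref{inv}). By Rouch\'e's theorem it has exactly one zero $t_j^*$ in $D_j$, and this zero is simple. The point $t_j^*$ is the same for both signs, because $Z(\k_*)$ is. This proves the first assertion of the lemma.

The residue $\Pi_j$ of $(\cH^\pm)^{-1}$ at $t_j^*$ has rank one. Integrating (\ref{inv}) over $\partial D_j$, we find that its row and its column with index $b_j$ have the entries
$$
(2\rho_j)^{-1}\delta_{b,b_j}+O\big(\theta|\rho_j|^{-1}\langle b-b_j\rangle^{-8}\big).
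$$
A rank one matrix is determined by these entries, so
\begin{equation}\label{res}
\Big|(\Pi_j)_{b,\tilde b}-\frac{\delta_{b,b_j}\delta_{\tilde b,b_j}}{2\rho_j}\Big|\le\frac{C\theta}{|\rho_j|}\langle b-b_j\rangle^{-8}\langle\tilde b-b_j\rangle^{-8}.
\end{equation}

{\it 4) Comparison with the free resolvent.} Let $T$ be any sheet in (\ref{F}). Define $G^0$ by (\ref{G}), with $\cH^0$ in place of $\cH^\pm$ and with the residues taken at those $t_j$ for which $t_j^*\in T$. It is the same operator for both signs. It acts on $f_{b'}$ by convolution with a kernel bounded by $Ce^{2LY}/|\rho_{b'}|$ for $|z|\le2L$. Hence, in $L^2(X)$,
\begin{equation}\label{G0}
\|G^0\|\le Ce^{2LY}N^{-1/3}.
\end{equation}
We prove that
\begin{equation}\label{diff}
\|(G^\pm-G^0)\partial_z^\nu f\|\le C\theta e^{2LY}\log N\,\|f\|,\qquad\nu=0,1 .
\end{equation}
For $\nu=1$ we take $f\in H^1(X)$ vanishing near $z=\pm L$, so that $\partial_z$ multiplies $\hat f_b(t)$ by $i(t+b_z)$. Pair the left side with $g\in L^2(X)$.

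Consider first the residues. We have $|t_j^*+\tilde b_z|\le C|\rho_j|\langle\tilde b-b_j\rangle$ and $|\hat f_b(t)|\le Ce^{LY}\|f_{b'}\|$ for $|\Im t|\le Y$. So the errors in (\ref{res}) contribute at most
$$
C\theta e^{2LY}\sum_j\sum_{b',\tilde b'}\frac{\|g_{b'}\|\,\|f_{\tilde b'}\|}{\langle b'-b_j'\rangle^6\langle\tilde b'-b_j'\rangle^6}\le C\theta e^{2LY}\|f\|\,\|g\|.
$$
In the main term of (\ref{res}) we still have to replace $t_j^*$ by $t_j$. This changes only the block $(b_j',b_j')$, by $O(e^{2LY}|t_j^*-t_j|)$, which is smaller.

Consider next the line $\Im t=Y$. There $|t+b_z|\ge1$, so
$$
|t+\tilde b_z|^\nu\le|t+b_z|^{1/2}|t+\tilde b_z|^{1/2}\langle b-\tilde b\rangle^{1/2}.
$$
Put $\tilde\Lambda=\diag(|t+b_z|/|p_b|)^{1/2}$. By (\ref{inv}) and the Schur test, the line contributes at most $C\theta\int\|\tilde\Lambda\hat f(t)\|\,\|\tilde\Lambda\hat g(\bar t)\|\,|dt|$. The sum over $b_z$ and the integral over a period combine into an integral over the whole line. By (\ref{p}),
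$$
\int\|\tilde\Lambda\hat f(t)\|^2|dt|\le\sum_{b'}\int_{\Im\z=Y}\frac{\big|\int f_{b'}(z)e^{-i\z z}dz\big|^2}{\dist(\z,\{\pm\rho_{b'}\})}\,|d\z|\le Ce^{2LY}\log N\,\|f\|^2 .
$$
Here we used Plancherel's identity where the distance is at least $1$, and the supremum of the numerator elsewhere. The distance is at least $N^{-2}$, because the line misses the discs. The same bound holds for $g$, and (\ref{diff}) follows.

{\it 5) Conclusion.} We have $e^{2LY}=N^{o(1)}$. In (\ref{K}) the only term with a derivative is $-2(G^+-G^-)\partial_z(\chi'\psi)$, and $G^0$ cancels in it. By (\ref{G0}) and (\ref{diff}),
$$
\|K(\k_*,T)\psi\|_{L^2(X)}\le CN^{-1/50}\|\psi\|_{L^2(X)},\qquad\psi\in H^1(X),
$$
uniformly in $T$. Thus $w(\k_*,T)\ne0$ for every factor of (\ref{F}). \qed

\subsection{Proof of Theorem \ref{T2}.}\label{S33}

Suppose that the theorem fails at $\l$. Let $\mathcal B$ be the real part of the ball in Lemma \ref{L23} ii). Take $N$ large, and choose $\k_*=\xi+is_*\o$ by Lemma \ref{L34}. Note that $s_*\le N=\exp(M^{3/2})$. We show that $\cF_M(\k_*)=0$, contrary to Lemma \ref{L35}.

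Let $\k(s)=\xi+is\o$, now also for complex $s$. For $s\in[0,s_*]$, call $t\in Z(\k(s))$ {\it reachable} if it is the end of a continuous curve of exponents over some interval $[s',s]\subset[0,s]$ which starts in $|\Im t|\le1$. By Theorem \ref{T3}, reachable exponents satisfy $|\Im t|<2M$.

For each $s\in[0,s_*]$ choose a level $Y_s\in(2M+1,2M+2)$ and a disc $B_s\subset\C$ centred at $s$, with the following two properties:
\begin{itemize}
\item the lines $\Im t=\pm Y_s$ carry no exponents over $B_s$;
\item the distinct exponents between these lines are locally holomorphic and do not meet over $B_s\setminus\{s\}$.
\end{itemize}
This is possible by Lemma \ref{L22} ii). The exponents are then given by Puiseux series. So two of them which are related by continuation in the punctured disc have the same limit at its centre. For $s=s_*$ we take the level of Lemma \ref{L35}.

By compactness there are points $0=s_0<s_0'<s_1<\dots<s_{m-1}'<s_m=s_*$ with $s_j'\in B_{s_j}\cap B_{s_{j+1}}$. We construct a sheet over each $\k(s_j')$ such that
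\begin{itemize}
\item[a)] $w$ vanishes identically near $s_j'$ along the transported sheet;
\item[b)] all its displaced points are reachable.
\end{itemize}
For small $s>0$ the sheet $T_\delta$ has both properties, by Lemma \ref{L23} ii). We transport it along the real axis to $s_0'$.

Given the sheet at $s_j'$, its displaced points lie in $|\Im t|<2M$ by b). So we can transport it within $B_{s_{j+1}}$ to $s_{j+1}'$, along the real axis with a small detour around the centre. Property a) persists by analytic continuation.

To check b), let $t''$ be displaced at the end of a step, and let $t'$ be the exponent from which it came. The real branches through $t'$ and $t''$ have the same limit at the centre. So $t'$ and $t''$ are joined by a continuous curve of exponents over the real interval. If this curve meets $|\Im t|\le1$, then $t''$ is reachable. If it does not, then $\Im t'$ and $\Im t''$ have the same sign. In that case $t'$ is displaced, hence reachable, and so is $t''$. The same argument applies to the first step, which has no detour.

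In the last disc the exponents are holomorphic and distinct also at the centre, by Lemma \ref{L35}. So we can transport the sheet to $s_*$ itself. We obtain a sheet $T$ over $\k_*$ with $w(\k_*,T)=0$ and with displaced points in $|\Im t|<2M$. Thus $\cF_M(\k_*)=0$. \qed

\subsection{Proof of Theorem \ref{T1}.}\lowercase{}\label{S34}

We first locate the singular spectrum of the fibers. Near any real point $(\k_0,\l_0)$, apply Lemma \ref{L22} ii). Outside the zero set of a nonzero holomorphic function (the discriminants of the reduced polynomials), the distinct exponents in the strip are locally holomorphic in $(\k,\l)$.

Take a small complex ball about a real point outside this zero set. Its subset $\{\k\ \text{real},\ \Im\l>0\}$ is connected, and no exponent is real there. So on this subset the physical sheet coincides with one transported sheet. Consequently the physical $G^\pm$, $K$ and $w$ extend holomorphically to the ball. By Lemma \ref{L23} i), the extension of $w$ is not identically zero. Near a real point where $w\ne0$, the same lemma shows that $((H(\k)-\l)^{-1}f,f)$ is bounded as $\Im\l\downarrow0$, for all $f\in L^2(X)$. The spectral measure of $f$ is therefore absolutely continuous there \cite[Theorem XIII.19]{RS}.

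Countably many balls suffice. We repeat the construction with $L$ replaced by $L+1,L+2,\dots$, so as to cover a dense set of vectors $f$. We obtain a set $\Sigma\subset\R^{d-1}\times\R$ with the following properties. It is a countable union of zero sets of nonzero real analytic functions on balls. For every $\k$, the singular spectral measure of $H(\k)$ is carried by the slice $\Sigma_\k$. For almost every $\k$ this slice is countable, so that $H(\k)$ has no singular continuous spectrum.

The set $\Sigma$ is contained in countably many real analytic hypersurfaces. By Sard's theorem, the critical values of their projections to $\k$ form a null set. Outside it, $\Sigma$ is covered by countably many graphs $\l=e_n(\k)$, with $e_n$ real analytic on a ball.

Let $A\subset\R$ be a Borel set of measure zero. If $e_n$ is not constant, then $e_n^{-1}(A)$ has measure zero. If $e_n$ is constant, then by Theorem \ref{T2} its value is an eigenvalue of $H(\k)$ only for a null set of $\k$. Hence the spectral projection of $H(\k)$ on $A$ vanishes for almost every $\k$. So does the spectral projection of $H$ on $A$. \qed

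\begin{thebibliography}{FLW}

\bibitem[DS]{DS} E. B. Davies, B. Simon, Scattering theory for systems with different spatial asymptotics on the left and right, Comm. Math. Phys. 63 (1978), 277--301.

\bibitem[FLW]{FLW} C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, Edge states in honeycomb structures, Ann. PDE 2 (2016), Art. 12.

\bibitem[FKT]{FKT} J. Feldman, H. Kn\"orrer, E. Trubowitz, The perturbatively stable spectrum of a periodic Schr\"odinger operator, Invent. Math. 100 (1990), 259--300.

\bibitem[FK]{FK} N. Filonov, F. Klopp, Absolute continuity of the spectrum of a Schr\"odinger operator with a potential which is periodic in some directions and decays in others, Doc. Math. 9 (2004), 107--121; erratum, 135--136.

\bibitem[G]{G} C. G\'erard, Resonance theory for periodic Schr\"odinger operators, Bull. Soc. Math. France 118 (1990), 27--54.

\bibitem[HK]{HK} R. Hempel, M. Kohlmann, A variational approach to dislocation problems for periodic Schr\"odinger operators, J. Math. Anal. Appl. 381 (2011), 166--178.

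\bibitem[HR]{HR} V. Hoang, M. Radosz, Absence of bound states for waveguides in two-dimensional periodic structures, J. Math. Phys. 55 (2014), 033506.

\bibitem[IK]{IK} A. Iantchenko, E. Korotyaev, Periodic Jacobi operator with finitely supported perturbations: the inverse resonance problem, arXiv:1105.3397.

\bibitem[Ka]{Ka} Yu. Karpeshina, Perturbation theory for the Schr\"odinger operator with a periodic potential, Lecture Notes in Math. 1663, Springer, 1997.

\bibitem[K]{K} E. Korotyaev, Resonance theory for perturbed Hill operator, arXiv:1107.2689.

\bibitem[Ku]{Ku} P. Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. 53 (2016), 343--414.

\bibitem[KO]{KO} P. Kuchment, B. Ong, On guided waves in photonic crystal waveguides, Contemp. Math. 339 (2003), 105--115.

\bibitem[KV]{KV} P. Kuchment, B. Vainberg, On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials, Comm. Partial Differential Equations 25 (2000), 1809--1826.

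\bibitem[Li]{Li} W. Liu, Irreducibility of the Bloch variety for periodic Schr\"odinger operators in arbitrary dimension, arXiv:2609.16763.

\bibitem[RS]{RS} M. Reed, B. Simon, Methods of modern mathematical physics IV, Academic Press, 1978.

\bibitem[T]{T} L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, Comm. Math. Phys. 33 (1973), 335--343.

\end{thebibliography}

\end{document}
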